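# Leaf counts and the periodic orbit conjecture for compact complex threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a holomorphic foliation of a compact complex threefold, all of whose leaves are compact, has leaves of bounded volume and finite holonomy. No Kähler hypothesis is made. This settles the holomorphic periodic orbit conjecture in dimension three, and is the complex counterpart of Epstein's theorem on periodic flows. The proof follows the number of points in which a leaf meets a fixed transverse section. Unstable leaves with bounded counts sweep out surfaces. Near a compact union of such surfaces, an index computation produces a closed non-singular 1-form along the leaves, and this form prevents the counts from tending to infinity in a holomorphic family. We also show that the statement fails for transversely holomorphic foliations of the same codimension.

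## 1 Introduction and main results

Let $\mathcal F$ be a regular foliation of a compact connected manifold $M$, with all leaves compact. A leaf is *stable* if its holonomy group is finite. Epstein showed that all leaves are stable if and only if their volumes are bounded, and if and only if the leaf space is Hausdorff [Eps76]. The *periodic orbit conjecture* asserts that these conditions always hold. It is true for flows on three-manifolds [Eps72], and more generally in real codimension two [EMS77, Vog76]. Sullivan, Thurston, and Epstein and Vogt disproved it in higher real codimension [Sul76, EV78].

For holomorphic foliations it holds on Kähler manifolds [EMS77, Per], in complex codimension one [Kau78], and for the orbits of a holomorphic vector field [Hol77]. For foliations by curves, a plurinegative taming form can replace the Kähler form [Iva]. Müller found an unstable example on a non-compact complex manifold; see [Hol80]. Ribón records the general holomorphic problem as open [Rib26a, Rib26b]. Its first case is that of curves on a threefold. There the real codimension is four, as in the examples of Sullivan and Thurston.

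**Leaf counts.** We measure a leaf by its returns to a transverse section.

**Definition 1.1** (*leaf count*). Cover $M$ by finitely many flow boxes, each relatively compact in a larger one, with transverse sections $\Sigma_1,\dots,\Sigma_l$. The *count* of a leaf $L$ is $\nu(L)=\sum_j\#(L\cap\Sigma_j)$.

The count is finite and lower semicontinuous on $M$. Its ratio to the volume is bounded above and below by positive constants.

**Threefolds.** Our main result is the following.

**Theorem A.** *Let $\mathcal F$ be a regular holomorphic foliation of a compact complex threefold, with all leaves compact. Then the leaf counts are bounded. Equivalently, the leaves have bounded volume, and every leaf is stable.*

**Corollary A.1.** *The leaves of $\mathcal F$ are the fibres of a holomorphic map onto a compact normal complex space with quotient singularities.*

The closest earlier result is due to Ribón [Rib26b, Theorem 1]. He proves that, in complex codimension two, each connected component of the set of unstable leaves contains a compact invariant hypersurface. On this hypersurface the restricted foliation is stable and the leaves have Euler characteristic zero. Theorem A shows that on a threefold no unstable leaf exists.

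Two steps of our proof resemble arguments of Reis and Scárdua [RS26], who use leaf counts to characterize the plane foliation germs with a holomorphic first integral. They deduce periodicity of the holonomy from bounded counts by a pigeonhole argument. They then transport this information along a divisor, whose intersection matrix they control through the Camacho–Sad indices. Here the pigeonhole argument locates a divisor of unstable leaves. The indices are those of the logarithm of a holonomy map, and they show that the intersection matrix has corank at most one. An unstable leaf is elliptic, so its first cohomology has rank two. As a result, one of its cohomology classes extends to the nearby leaves.

The use of a closed form against a family of leaves of growing volume goes back to [EMS77], where the form has top degree on the leaves. We only obtain a 1-form. The holomorphic variation of the periods makes up the difference.

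**Transversely holomorphic foliations.** This last step uses the complex structure of the leaves, and no purely transverse argument can replace it.

**Theorem B.** *There is a transversely holomorphic foliation by circles, of complex codimension two, on a closed five-manifold, whose leaf counts are unbounded.*

The example adapts Thurston's construction on a Heisenberg nilmanifold [Sul76]. We make no claim about holomorphic foliations in dimension greater than three.

**Structure of the paper.** Section 2 recalls the results we quote and describes unipotent germs with finite orbits. Section 3 organizes the leaves into a complex space. The closed 1-form is constructed in Section 4. Theorem A is proved in Section 5, and Theorem B in Section 6.

## 2 Preliminaries

### 2.1 Germs with finite orbits

A germ in $\operatorname{Diff}(\mathbb C^n,0)$, or a finitely generated group of germs, has *finite orbits* if the pseudogroup generated by suitable representatives has only finite orbits. Holonomy groups of foliations with compact leaves have this property. We use the following results.

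- **(F1)** A germ in $\operatorname{Diff}(\mathbb C,0)$ with finite orbits has finite order [MM80, Théorème 2].
- **(F2)** A finitely generated subgroup of $\operatorname{Diff}(\mathbb C^2,0)$ with finite orbits is virtually solvable [RR17].
- **(F3)** If $h\in\operatorname{Diff}(\mathbb C^2,0)$ has finite orbits, some iterate $h^j$, $j\ge1$, fixes pointwise a curve through $0$ [LR].
- **(F4)** Suppose that $h\in\operatorname{Diff}(\mathbb C^2,0)$ preserves an irreducible formal curve, and that its restriction to this curve is tangent to the identity and different from it. Then $h$ has an infinite orbit converging to $0$ [LRRS, Theorem 1].
- **(F5)** A formal plane vector field with an isolated singularity can be reduced by blow-ups [Sei68]. A reduced singularity has exactly two formal invariant curves, which are smooth and transverse. It is either a saddle-node or has two nonzero eigenvalues with ratio outside $\mathbb Q_{>0}$. If the reduction has no dicritical component and no saddle-node, the multiplicity of the union of the formal invariant curves exceeds that of the vector field by one ([CLS84]; see [MS04] for the formal case).

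We also use an observation from [LR, Rib26b]. Suppose that a plane germ with finite orbits fixes a curve pointwise. Along the curve its eigenvalues are $1$ and its Jacobian determinant. The latter has modulus one, by the stable manifold theorem, and is holomorphic. Hence:

- **(F6)** The eigenvalues are constant along each branch of a curve of fixed points.

Finally, a germ $h$ that fixes a *singular* curve pointwise is tangent to the identity, because a reduced equation of the curve divides $h-\mathrm{id}$.

### 2.2 Pseudoconcave sets

A closed subset of an open set in $\mathbb C^2$ is *pseudoconcave* if its complement is locally pseudoconvex. Equivalently, it satisfies the local maximum principle for plurisubharmonic functions [Slo81]. Thus a closed set containing a germ of curve through each of its points is pseudoconcave. Decreasing intersections of pseudoconcave sets are pseudoconcave, and a pseudoconcave subset of a curve is locally a union of branches. We need two further classical theorems.

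- **(F7)** (Oka–Nishino) If $E$ is pseudoconcave, so is the set of points of $E$ near which $E$ is not an analytic curve [Nis62], [Nis01, Chapter 4].
- **(F8)** (Sierpiński) A compact connected metric space cannot be partitioned into countably many, and at least two, non-empty closed sets [Sie18].

### 2.3 Unipotent germs

Let $h\ne\mathrm{id}$ be a plane germ with finite orbits and unipotent linear part, whose fixed set is a curve $P$. Let $I$ be the ideal of $P$. By (F6), the operator $h^*-1$ maps $I^j$ into $I^{j+1}$ for all $j\ge0$. Hence the series $X=\log h^*$ defines a vector field on the formal completion along $P$, with $h=\exp X$.

At each point of $P$, the components of $X$ and those of $h-\mathrm{id}$ generate the same formal ideal. We can therefore write $X=sX_0$, where $s$ is holomorphic, $\{s=0\}=P$, and $X_0$ has isolated singularities.

**Lemma 2.1.**

(a) *The irreducible formal invariant curves of $X_0$ are the branches of $P$.*

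(b) *If $X_0$ has a reduced singularity, there are holomorphic coordinates in which*
$$X=x^\lambda y^\mu\,(a\,x\partial_x+b\,y\partial_y),\qquad \lambda,\mu\ge1,\qquad a(0)b(0)\ne0. \tag{2.1}$$

(c) *$X_0$ is singular if and only if $P$ is singular.*

*Proof.* (a) On an invariant curve not contained in $P$, the field $X$ is nonzero. This contradicts (F4). Conversely, $X_0$ is regular at a generic point of a branch of $P$. Its invariant curve through that point lies in $P$, so the branch is invariant.

(b) By (a) and (F5), we may take the two invariant curves as coordinate axes. This gives the expression (2.1), and it remains to exclude a saddle-node. Suppose that $b(0)=b_0\neq0$ and $a(x,0)=a_0x^p+\cdots$, with $p\ge1$ and $a_0\ne0$. Put $w=x^\lambda y^\mu$. Then
$$h(x,y)=\bigl(x(1+w\tilde a),\,y(1+w\tilde b)\bigr),$$
where $\tilde a,\tilde b$ are holomorphic and congruent to $a,b$ modulo $w$. Set $u=-1/(\mu b_0w)$ and $v=\mu b_0/(pa_0x^p)$. As $(x,y/x^p)\to0$,
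$$u\circ h=u+1+o(1),\qquad v\circ h=v+\frac{1+o(1)}u .$$
Fix $K>\mu+\lambda/p$, and consider the non-empty region
$$|\arg u|<\pi/8,\qquad |\arg v|<\pi/4,\qquad |v|>R,\qquad |u|>|v|^K .$$
Since $|y/x^p|^\mu$ is a constant multiple of $|v|^{\mu+\lambda/p}/|u|$, both $x$ and $y/x^p$ tend to zero uniformly on this region as $R\to\infty$.

For large $R$, the increments of $u$ and $v$ lie in the respective sectors. Moreover $|v|$ increases, by a factor at most $1+2/(R|u|)$, while $|u|$ increases by a factor at least $1+1/(2|u|)$. Hence $h$ maps the region into itself with infinite orbits, a contradiction.

(c) If $X_0$ is regular, $P$ is smooth by (a). If $X_0$ is singular, $X$ has order at least two, so $h$ is tangent to the identity. Its lift to the blow-up fixes the exceptional curve pointwise, is unipotent along it, and has finite orbits. The same holds at each step of the reduction. By (a) and (b), there is no dicritical component and no saddle-node. By (F5), $P$ has multiplicity at least two. ∎

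## 3 Leaves with bounded counts

In Sections 3 to 5, $\mathcal F$ is a regular holomorphic foliation by compact curves on a compact connected threefold $M$. We write $B$ for the union of the unstable leaves and put $U=M\setminus B$. By Reeb's local stability theorem, $U$ is open and $\nu$ is locally bounded on $U$.

The curve $P_x$ below is the *torsion locus* of [Rib26a]. Its continuity, and that of the lattices $\Lambda_L$, are close to results in [Rib26b, §2]. We give direct proofs in our setting.

### 3.1 The holonomy of an unstable leaf

**Lemma 3.1.** *The set $U$ is dense and connected, and all leaves without holonomy have the same genus $g$. Every unstable leaf is elliptic.*

*Proof.* The leaves with non-trivial holonomy lie in a countable union of proper analytic subsets of open sets. Hence the closed set $B$ has zero five-dimensional Hausdorff measure, and $U$ is dense and connected. Inside $U$ these leaves form a proper analytic subset. Its complement is connected, and the genus is locally constant there.

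Let $L$ be unstable, with holonomy group $G$ and holonomy covering $\widetilde L$. A compact connected subsurface of $\widetilde L$ lifts to the nearby leaves. The lift to a leaf without holonomy is injective, since a double point would give a fixed point of a non-trivial holonomy map. Thus $\widetilde L$ has genus at most $g$. A handle would have infinitely many disjoint translates under $G$, so $\widetilde L$ is planar.

By (F2), $G$ is virtually solvable, so it has one or two ends. Hence $\widetilde L$ is topologically a plane or an annulus, and $\pi_1(L)$ is infinite and virtually solvable. Therefore $L$ is a torus. ∎

**Lemma 3.2.** *Let $x\in B$, let $\Sigma$ be a transverse section at $x$, and let $G$ be the holonomy group at $x$.*

(a) *There is a largest $G$-invariant germ of curve $P_x\subset\Sigma$, and $G$ acts on it through a finite group. It is the fixed set of every $h\in G$ of infinite order that has no root of unity other than $1$ as an eigenvalue.*

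(b) *The leaves through the points of $P_x$ near $x$ are unstable and have bounded counts. For such a point $y$, the germ of $P_x$ at $y$ is $P_y$.*

(c) *If $x_n\to x$ in $\Sigma$ and the leaves through the $x_n$ have bounded counts, then $x_n\in P_x$ for large $n$.*

*Proof.* The group $G$ is infinite, abelian and finitely generated, so it contains an element $h$ as in (a). With $A=Dh(x)$, we have
$$h^j(z)-z=\bigl(1+A+\dots+A^{j-1}+o(1)\bigr)\bigl(h(z)-z\bigr).$$
The matrix $1+\dots+A^{j-1}$ is invertible. Hence $\operatorname{Fix}(h^j)=\operatorname{Fix}(h)$ as germs, for every $j\ge1$.

(a) By (F3), $\operatorname{Fix}(h)$ is a curve. It is $G$-invariant because $G$ is abelian. Applying (F1) on the normalized branches shows that $G$ acts through a finite group on any invariant curve. Such a curve is therefore fixed by an iterate of $h$, and lies in $\operatorname{Fix}(h)$.

(b) Since the action on $P_x$ is finite, these leaves stay in a tubular neighbourhood of the leaf of $x$ and cover it with bounded degree. The germ of $h$ at $y$ has infinite order. By (F6) it has the same eigenvalues as at $x$, so (a) applies to it.

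(c) Suppose that each of these leaves meets $\Sigma$ in at most $m$ points. For large $n$, two of the points $x_n,h(x_n),\dots,h^m(x_n)$ coincide. Thus $x_n\in\operatorname{Fix}(h^{m!})=P_x$. ∎

The proof of (c) is the pigeonhole argument of [RS26, §3.1].

### 3.2 The space of leaves

For $x\in U$, put $P_x=\Sigma$. In all cases, the leaves through a small invariant representative of $P_x$ correspond to the orbits of a finite group. We use the quotients of the $P_x$ by these groups as charts on the set $\mathcal Y$ of all leaves. They are compatible by Lemma 3.2(b). A small chart consists of leaves in a small tubular neighbourhood, so $\mathcal Y$ is a Hausdorff reduced complex space.

The space $\mathcal Y$ is the disjoint union of a connected surface $\mathcal U$, formed by the stable leaves, and a curve $\mathcal B$, formed by the unstable ones. If $B\neq\emptyset$, its topology is finer than the quotient topology. By Lemma 3.2,
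$$\nu\text{ is locally bounded on }\mathcal Y,\qquad \{\nu\le m\}\text{ is compact for every }m. \tag{3.1}$$
In particular, $\mathcal B$ has countably many irreducible components.

Call an elliptic leaf $L$ *virtually unipotent* if all eigenvalues of its linear holonomy are roots of unity. In that case, let $\Lambda_L\subset H_1(L,\mathbb Z)$ consist of the classes with unipotent holonomy. Otherwise, let $\Lambda_L$ be the kernel of the action on $P_x$, where $x\in L$.

**Lemma 3.3.** *The subgroup $\Lambda_L$ has finite index and acts trivially on $P_x$. Being virtually unipotent is a locally constant property on $\mathcal B$, and it holds wherever $P_x$ is singular. The groups $\Lambda_L$ form a local system on $\mathcal B$, and on $\mathcal U$ if $g=1$. The ratio of the periods of a holomorphic 1-form over a local basis of $\Lambda_L$ is holomorphic in $L$.*

*Proof.* The index is finite by construction. A unipotent automorphism of finite order of the germ $P_x$ is the identity, so $\Lambda_L$ acts trivially. If $P_x$ is singular, the subgroup of finite index that fixes it pointwise is tangent to the identity, so $L$ is virtually unipotent.

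Let $x\in B$, and let $y\in P_x\setminus\{x\}$ be close to $x$, on the leaf $L_y$. The covering $L_y\to L$ identifies $H_1(L_y,\mathbb Z)$ with the stabilizer of $y$. This stabilizer fixes pointwise the branch through $y$. By (F6), its elements have the same eigenvalues at $x$ and at $y$. This proves local constancy, and gives $\Lambda_{L_y}=\Lambda_L$ in the virtually unipotent case. In the other case $P_x$ is smooth, and both groups equal the stabilizer. For $x\in U$, both groups equal the kernel of the holonomy.

Finally, the covering associated with $\Lambda_L$ turns the union of the leaves through $P_x$ into a smooth proper family of elliptic curves over $P_x$. Its period map is holomorphic. ∎

## 4 Compact divisors of unstable leaves

Let $\mathcal K$ be a compact connected union of irreducible components of $\mathcal B$, and let $V\subset M$ be the union of its leaves. By Lemma 3.2(c), $V$ is a compact analytic hypersurface. At $x\in V$, its trace on a transverse section consists of some of the branches of $P_x$.

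**Proposition 4.1.** *There are an open neighbourhood $W$ of $V$, a finite covering $\widehat W\to W$, and a smooth real 1-form $\alpha$ along the leaves of the lifted foliation, with the following properties. The form $\alpha$ vanishes nowhere, is closed on each leaf, and has integer periods on all loops contained in leaves.*

### 4.1 A torus action

The $j$-invariant of the elliptic curve with period lattice $\Lambda_L$ is holomorphic on $\mathcal K$, hence constant. This has two consequences. First, the leaves in $V$ belong to countably many isomorphism classes. Second, the local system $\Lambda$ has finite monodromy.

A connected finite covering of $V$ therefore trivializes $\Lambda$. It extends to a neighbourhood that retracts by deformation onto $V$. For the rest of this section we work on this covering and keep the notation $V$.

The real two-torus $\mathbb T=(\Lambda\otimes\mathbb R)/\Lambda$ now acts continuously on $V$, by translations along the leaves. The stabilizer of a leaf $p$ has finite order $d_p=[H_1(p,\mathbb Z):\Lambda]$. Let $V_1,\dots,V_r$ be the irreducible components of $V$. The quotient $C=V/\mathbb T$ is a compact complex curve with components $C_i=V_i/\mathbb T$. Let $d_i$ be the generic value of $d_p$ on $C_i$, and let $n$ be a common multiple of all the $d_p$.

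If $E$ is a continuous $\mathbb T$-equivariant complex line bundle on $V$, then $E^n$ descends to $C$. We put
$$\deg_iE=\frac1{nd_i}\deg\bigl((E^n/\mathbb T)|_{C_i}\bigr).$$
Topological line bundles on $C$ are classified by their degrees on the $C_i$. Thus all $\deg_iE$ vanish if and only if $E^n$ has a continuous invariant section without zeros.

Local equations of $V_j$ can be chosen constant on plaques. Hence $\mathcal O(V_j)$ has a flat connection $\nabla$ along the leaves, for which its canonical section is flat. If $V$ is singular, all its leaves are virtually unipotent, by Lemma 3.3. The elements of $\Lambda$ are then unipotent and fix the trace of $V$ pointwise, so $\nabla$ has trivial monodromy along them. In this case $\nabla$ makes each $\mathcal O(V_j)|_V$ equivariant.

### 4.2 The intersection matrix

**Proposition 4.2.** *Suppose that $V$ is singular. The divisors $R=\sum r_jV_j$ such that $\deg_i\mathcal O(R)=0$ for all $i$ form a group of rank at most one.*

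The proof combines the index formula of [CS82], as in [RS26, §4.5], with the argument of Zariski's lemma. Step 3 parallels the treatment of rational chains in the Zariski decomposition of the canonical bundle of a foliation [Bru15, Chapter 8].

*Proof. Step 1: reduction of singularities.* Choose $\gamma\in\Lambda$ with non-trivial holonomy $h$. By the identity theorem, $h$ is non-trivial at every point $x$ of $V$. Its fixed set is $P_x$, by Lemma 3.2(a). Since $\gamma$ is a global section of $\Lambda$, the fields $X=\log h=sX_0$ of Section 2.3 on the various transverse sections correspond to each other under holonomy along $V$.

The field $X_0$ is singular along finitely many leaves of $V$. Along such a leaf the fixed curve is singular, by Lemma 2.1(c). Hence every element of $\Lambda$ is tangent to the identity there. Blow up this leaf. The foliation lifts to a regular foliation, and $\Lambda$ fixes pointwise the total transform of the fixed curve, with unipotent linear parts. So the total transform of $V$ again consists of compact leaves, carries the action of $\mathbb T$, and has degrees defined as above.

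Pull-back of divisors is injective, and it preserves the existence of an invariant section without zeros. It therefore suffices to prove the proposition after any number of such blow-ups.

By (F5), we may assume that all singularities of $X_0$ on $V$ are reduced. After blowing up each of them once more, the $V_i$ are smooth, and no holonomy map exchanges the two branches at a singularity. We call the singular leaves *nodes*. At a node, (2.1) holds. One of its two branches may lie outside $V$.

*Step 2: residue formulas.* Fix $i$ and a leaf $p\subset V_i$. Take transverse coordinates with $V_i=\{y=0\}$, and let $\mu=\mu_i\geq1$ be the order of $s$ along $V_i$. Then
$$X=y^\mu\bigl((A(x)+O(y))\,\partial_x+(A'(x)+O(y))\,y\partial_y\bigr)$$
for holomorphic functions $A$ and $A'$. Away from the nodes $A$ does not vanish, and at a node it has order $\lambda+1$.

The equation $dy/y=(A'/A)\,dx$ defines a meromorphic connection on the normal bundle $\mathcal N_i=\mathcal O(V_i)|_{V_i}$. It is independent of the coordinates and invariant under holonomy. Its horizontal sections are $x^{c_p}$ times a unit, where $c_p=b(0)/a(0)$ at a node and $c_p=0$ elsewhere.

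The holonomy of $p$ acts on the $x$-axis through a cyclic group of order $k_p=d_p/d_i$. After linearizing this action, $z=x^{k_p}$ is a coordinate on $C_i$. The residue theorem for $\mathcal N_i^n/\mathbb T$, and the count of the zeros of the canonical section of $\mathcal O(V_j)$, give
$$\deg_i\mathcal O(V_i)=\sum_{p\subset V_i}\frac{c_p}{d_p},\qquad \deg_i\mathcal O(V_j)=\sum_{p\subset V_i\cap V_j}\frac1{d_p}\quad(j\ne i). \tag{4.1}$$

Next, $(y^\mu A\,\partial_x)^n$ defines a section of $(\mathcal N_i^{-\mu n}/\mathbb T)\otimes T_{C_i}^n$. Since $\partial_x=k_px^{k_p-1}\partial_z$, its order at $p$ is $n(1+\lambda/k_p)$ at a node and $n(1-1/k_p)$ elsewhere. Put
$$\kappa_p=\frac{\lambda+\mu c_p}{k_p}\ \text{ at a node},\qquad \kappa_p=-\frac1{k_p}\ \text{ elsewhere}.$$
Comparing degrees and using (4.1), we obtain
$$\sum_{p\in C_i}(1+\kappa_p)=2-2\,\mathrm{genus}(C_i). \tag{4.2}$$
Only finitely many terms are nonzero.

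*Step 3: integral leaves.* Let $\Gamma_p\subset(\mathbb C^*)^2$ be the finite group of pairs of eigenvalues of the holonomy of $p$, the first tangent to $V_i$ and the second normal to it. The pairs with first entry $1$ form a cyclic group. By (F6), its order $e$ does not depend on $p\in C_i$.

The bundle $\mathcal N_i^e$, with its connection, descends to $C_i$ minus a finite set. If $(\exp(2\pi i/k_p),\eta)\in\Gamma_p$, its monodromy around $p$ is $\varepsilon_p=(\exp(2\pi ic_p/k_p)/\eta)^e$. We have $\prod_p\varepsilon_p=1$. Also, for $m\in\mathbb Z$,
$$\varepsilon_p^m=1\iff\bigl(\exp(2\pi im/k_p),\,\exp(2\pi imc_p/k_p)\bigr)\in\Gamma_p. \tag{4.3}$$

Call $p$ *integral* if $\kappa_p=1/m$ for a nonzero integer $m$ with $\varepsilon_p^m=1$. A leaf that is not a node is integral, with $m=-k_p$. For a node, write $a,b$ for $a(0),b(0)$. By (4.3), the node is integral exactly when $\lambda a+\mu b\neq0$ and
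$$\Bigl(\exp\frac{2\pi ia}{\lambda a+\mu b},\ \exp\frac{2\pi ib}{\lambda a+\mu b}\Bigr)\in\Gamma_p .$$
This condition is symmetric in the two branches. It implies that $c_p$ is rational. Since the singularity is reduced, $c_p<0$ at every integral node.

Let $\sigma_i$ be the sum of the $\kappa_p$ over the non-integral nodes of $V_i$. By (4.2), it is real. We claim that
$$\sigma_i\le0. \tag{4.4}$$
For an integral leaf, $1+\kappa_p$ is either $0$ or at least $1/2$. In the first case $m=-1$, so $\varepsilon_p=1$. The claim is trivial if there is no non-integral node, and it follows from (4.2) if there are at least two.

Suppose that there is exactly one, $p_0$, and that $\kappa_{p_0}>0$. By (4.2), $C_i$ is rational and
$$\sum_{p\ne p_0}(1+\kappa_p)=1-\kappa_{p_0}<1.$$
At most one term on the left is nonzero. If there is none, then $\kappa_{p_0}=1$ and $\varepsilon_{p_0}=1$. If there is one, at $p_1$, then $\kappa_{p_1}=-1/m$ and $\varepsilon_{p_1}^m=1$ for some $m\ge2$. In that case $\kappa_{p_0}=1/m$ and $\varepsilon_{p_0}=\varepsilon_{p_1}^{-1}$. In both cases $p_0$ is integral, a contradiction. This proves (4.4).

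*Step 4: the sign of the intersection form.* By (4.1), the rational matrix $Q_{ij}=\deg_i\mathcal O(V_j)$ is symmetric. For $t\in\mathbb R^r$,
$$Q(t)=\sum_{\text{nodes }p}\frac1{d_p}\operatorname{Re}\bigl(c_pt_i^2+2t_it_j+c_p^{-1}t_j^2\bigr).$$
Here $V_i=\{y=0\}$ and $V_j=\{x=0\}$ are the branches at $p$, and $t_j$ is read as $0$ if the second branch is not in $V$.

An integral node contributes $c_p(t_i+t_j/c_p)^2/d_p\le0$. At the other nodes we use
$$2t_it_j\le\frac\lambda\mu\,t_i^2+\frac\mu\lambda\,t_j^2.$$
The resulting coefficient of $t_i^2$ is $\operatorname{Re}(\lambda+\mu c_p)/(\mu d_p)=\operatorname{Re}\kappa_p/(\mu_id_i)$, and likewise for $t_j^2$. By (4.4),
$$Q(t)\le\sum_i\frac{\sigma_i}{\mu_id_i}\,t_i^2\le0 .$$

The off-diagonal entries of $Q$ are non-negative. So if $t\in\ker Q$, the vector $(|t_i|)$ also lies in $\ker Q$. If $t_i=0$, it follows that $t_j=0$ whenever $V_j$ meets $V_i$. Since $V$ is connected, $t=0$. Hence $\dim\ker Q\le1$. ∎

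### 4.3 Proof of Proposition 4.1

For a character $\chi$ of $\mathbb T$, let $E_\chi$ be the trivial line bundle on which $\mathbb T$ acts by $\chi$. The characters form a group $\mathbb Z^2$.

If $V$ is singular, consider the homomorphism
$$\mathbb Z^2\oplus\mathbb Z^r\to\mathbb Q^r,\qquad(\chi,R)\mapsto\bigl(\deg_i(E_\chi\otimes\mathcal O(R))\bigr)_i .$$
Its kernel has rank at least two. By Proposition 4.2, it contains a pair $(\chi,R)$ with $\chi\ne1$. If $V$ is smooth, then $r=1$, so $\deg_1E_\chi=0$ for some $\chi\neq1$. In that case we take $R=0$.

In both cases, $\mathcal O(nR)|_V$ has a continuous section $\sigma$ without zeros which transforms under $\mathbb T$ by a non-trivial character. On each leaf, $\nabla\sigma/\sigma$ is then $2\pi i$ times a nonzero translation-invariant real 1-form.

Both $\sigma$ and $\nabla\sigma$ are continuous on $V$. We can therefore approximate them uniformly on $V$ by $\sigma'$ and $\nabla\sigma'$, where $\sigma'$ is a smooth section on a neighbourhood of $V$. Indeed, in a flow box take $\sum_l\rho_l(y)\,\sigma(\cdot,y_l)$, where $(\rho_l)$ is a fine partition of unity near the trace of $V$ and $y_l$ is a point of this trace in the support of $\rho_l$. Then patch these sections with a fixed partition of unity. Put
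$$\alpha=\frac1{2\pi}\operatorname{Im}\frac{\nabla\sigma'}{\sigma'} .$$
This form has no zeros near $V$. It is closed along the leaves because $\nabla$ is flat.

On every leaf, $\mathcal O(nR)$ has a flat section $\sigma_0$ without zeros. Off $V$ this is the canonical section, and on $V$ it exists by the choice of $n$. Thus $\alpha=d\arg(\sigma'/\sigma_0)/2\pi$ has integer periods. ∎

## 5 Families with unbounded counts: proof of Theorem A

### 5.1 Normalized parametrizations

Let $W$, $\widehat W$ and $\alpha$ be as in Proposition 4.1, and let $W_0\Subset W$ be an open neighbourhood of $V$. Every compact leaf $\widehat L\subset\widehat W$ is elliptic, since it carries a 1-form without zeros. A holomorphic covering $f\colon\mathbb C\to\widehat L$ is *normalized* if
$$f^*\alpha=d(\operatorname{Re}\zeta+u)$$
for a function $u$ that descends to $\widehat L$.

The class of $\alpha$ is nonzero, so it is the class of the real part of a unique nonzero holomorphic 1-form. Hence a normalized covering exists and is unique up to translation. Its period lattice is determined by the elliptic curve $\widehat L$ and the class $[\alpha]\in H^1(\widehat L,\mathbb Z)$.

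**Lemma 5.1.** *Let $L_n\subset W_0$ be leaves with $\nu(L_n)\to\infty$, and let $f_n$ be normalized coverings of lifts $\widehat L_n$. After translations and passage to a subsequence, $f_n$ converges locally uniformly to a normalized covering of a lift of an unstable leaf.*

*Proof.* Let $e_1$ and $e_2=Je_1$ be the real vector fields tangent to the leaves with $\alpha(e_1)=1$ and $\alpha(e_2)=0$. Place the origin at a maximum of $u_n$, and take $u_n(0)=0$. Then $f_n^*\alpha=d\operatorname{Re}\zeta$ at $0$, so $df_n(0)$ sends $1$ to $e_1$.

We may assume that $x_n=f_n(0)$ converges to a point $x$. The leaf $\widehat L$ through $x$ covers a leaf contained in $\overline{W_0}$. That leaf is unstable because the counts diverge. Let $f\colon\mathbb C\to\widehat L$ be the holomorphic covering with $f(0)=x$ and $df(0)1=e_1$.

Put $\psi_n(s,t)=\exp(te_2)\exp(se_1)(x_n)$, and define $\psi$ in the same way from $x$. On a compact leaf, $\alpha$ defines a fibration over a circle. On the universal cover, its primitive is therefore a fibration over $\mathbb R$, each fibre of which is a single orbit of $e_2$. So $\psi_n$ and $\psi$ are universal coverings of their leaves. Moreover $\psi_n\to\psi$ in $C^\infty_{\rm loc}$.

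Write $\psi_n=f_n\circ\varphi_n$ and $\psi=f\circ\varphi$, where the diffeomorphisms $\varphi_n,\varphi\colon\mathbb R^2\to\mathbb C$ fix $0$. The diffeomorphisms $\Phi_n=\varphi_n\circ\varphi^{-1}$ of $\mathbb C$ are tangent to the identity at $0$. Their Beltrami coefficients tend to zero in $C^\infty_{\rm loc}$.

The maps $\Phi_n/\Phi_n(1)$ fix $0$ and $1$. By compactness of normalized quasiconformal embeddings, they form a normal family. Every limit is an injective entire function fixing $0$ and $1$, hence the identity. By the interior estimates for the Beltrami equation, the convergence is $C^1_{\rm loc}$. Evaluating derivatives at $0$ gives $\Phi_n(1)\to1$. Thus $\Phi_n\to\mathrm{id}$ and $f_n\to f$.

Finally, $f^*\alpha=d(\operatorname{Re}\zeta+u)$ with $u=\lim u_n\le0$. Since $du$ is periodic, $u$ is the sum of a real linear function and a periodic one. As $u$ is bounded above, the linear part is zero. So $f$ is normalized. ∎

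### 5.2 The period function

**Proposition 5.2.** *Let $\mathcal A\subset\mathcal Y$ be a closed analytic subset consisting of elliptic leaves. Let $\Omega$ be a connected open subset of $\mathcal A$, with compact boundary, whose leaves lie in $W_0$. Assume one of the following.*

(i) *The boundary $\partial\Omega$ is empty.*

(ii) *The leaves on which sequences $L_n\in\Omega$ with $\nu(L_n)\to\infty$ accumulate in $M$ belong to countably many isomorphism classes.*

*Then the counts are bounded on $\Omega$.*

*Proof.* Suppose that they are unbounded. Let $D$ be the degree of $\widehat W\to W$. Replace $\Lambda$ by $D!\,\Lambda$, so that $\Lambda_L\subset H_1(\widehat L,\mathbb Z)$ for every lift $\widehat L$ of a leaf $L\subset W$.

*Step 1: a holomorphic function.* Each lift of $L$ gives a nonzero homomorphism $a\colon\Lambda_L\to\mathbb Z$, by integration of $\alpha$. The periods are continuous in each chart and are integers, so this finite set of homomorphisms is locally constant in $L$. The pairs $(L,a)$ therefore form a finite unramified covering of a neighbourhood of $\overline\Omega$ in $\mathcal A$. Let $\widehat\Omega$ be a connected component of the preimage of $\Omega$.

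On $\widehat\Omega$ we have $a(\Lambda_L)=k\mathbb Z$ for a constant $k\ge1$. The normalized covering identifies $\Lambda_L$ with a lattice in $\mathbb C$ on which $a$ is the real part. This lattice has the form
$$\mathbb Z\,i\ell+\mathbb Z\,(k+is),\qquad\ell>0,\quad s\in\mathbb R/\ell\mathbb Z .$$
Put
$$q=\exp\Bigl(-2\pi i\,\frac{k+is}{i\ell}\Bigr)=\exp\Bigl(-\frac{2\pi(k+is)}\ell\Bigr).$$
This is well defined and $0<|q|<1$. By Lemma 3.3, $q$ is holomorphic on a neighbourhood of the closure of $\widehat\Omega$.

*Step 2: along a sequence in $\widehat\Omega$, we have $|q|\to1$ if and only if $\nu\to\infty$.* Where $\nu$ is bounded, $|q|$ stays away from $1$, by (3.1). Conversely, suppose that $\nu(L_n)\to\infty$ while $\ell_n$ remains bounded. The lattices then have fundamental domains in a fixed disc. By Lemma 5.1, a subsequence of the $L_n$ has bounded area, a contradiction.

In particular, $q$ is not constant.

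*Step 3: case (i).* By Step 2 and (3.1), the function $1/|q|$ attains a maximum on the connected complex space $\widehat\Omega$. Hence $q$ is constant, a contradiction.

*Step 4: case (ii).* Choose $r\in(0,1)$ greater than all values of $|q|$ over $\partial\Omega$. By Step 2 and (3.1), the set $\{|q|>r\}\subset\widehat\Omega$ is non-empty, and $q$ maps it properly to the annulus $\{r<|z|<1\}$. By the proper mapping theorem, the image is either discrete or the whole annulus. If it were discrete, a non-empty fibre would be open and closed in $\widehat\Omega$, and $q$ would be constant. So the image is the whole annulus.

Fix any $s\in\mathbb R$. For each large integer $n$, choose $(L_n,a_n)\in\widehat\Omega$ with
$$q(L_n,a_n)=\exp\bigl(-2\pi(k+is)/n\bigr).$$
Then $\ell_n=n$, and $k+is$ is a period of the normalized covering $f_n$ of a lift that induces $a_n$. By Step 2, $\nu(L_n)\to\infty$. By Lemma 5.1, $k+is$ is a period of a normalized covering of a lift of one of the leaves described in (ii).

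These lifts belong to countably many isomorphism classes, and each has countably many integral cohomology classes. Hence only countably many normalized period lattices occur. They cannot contain $k+is$ for every real $s$. ∎

### 5.3 The hierarchy of unstable leaves

We do not know beforehand that $B$ is analytic. Following Epstein [Eps72], put $B_0=B$. Let $B_{\beta+1}$ be the set of points of $B_\beta$ at which $\nu|_{B_\beta}$ is not locally bounded, and take intersections at limit ordinals. These sets are compact and saturated. Let $\mathcal B_\beta\subset\mathcal B$ be the closed set of leaves contained in $B_\beta$.

**Lemma 5.3.** *Each $\mathcal B_\beta$ is a union of irreducible components of $\mathcal B$, and $B_\beta$ is empty for large $\beta$.*

*Proof.* The sets $\{\nu\le m\}$ are closed in $M$. By Baire's theorem, $B_{\beta+1}\ne B_\beta$ unless $B_\beta$ is empty. This proves the second assertion.

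We show by induction that the trace of $B_\beta$ on each transverse section is pseudoconcave. For $\beta=0$ this follows from Lemma 3.2(b), and the property passes to limit ordinals.

Assume it for $\beta$, and let $x\in B_\beta$. If $\nu|_{B_\beta}$ is bounded near $x$, the trace lies in $P_x$ by Lemma 3.2(c). It is then a non-empty union of branches of $P_x$. Conversely, if the trace is a curve near $x$, it is invariant under holonomy. It then lies in $P_x$, and the counts on it are bounded. Thus $B_{\beta+1}$ is exactly the set of points at which the trace of $B_\beta$ is not a curve. Its trace is pseudoconcave by (F7).

Every $x\in B_\beta$ lies in $B_\gamma\setminus B_{\gamma+1}$ for some $\gamma\ge\beta$. Hence some branch of $P_x$ is contained in $B_\beta$. It follows that $\mathcal B_\beta$ meets the regular part of $\mathcal B$ in an open and closed set, and is the closure of that set. ∎

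### 5.4 Proof of Theorem A and of its corollary

*Proof of Theorem A.* In codimension one this is Kaup's theorem [Kau78]. We may therefore assume that the leaves are curves.

Let $\beta$ be the least ordinal such that all connected components of $\mathcal B_\beta$ are compact. It exists by Lemma 5.3. Then $B_\beta$ is a countable disjoint union of compact connected hypersurfaces of the kind studied in Section 4. By (F8), these are its connected components. By Section 4.1, the leaves in $B_\beta$ belong to countably many isomorphism classes.

For each component, choose a neighbourhood $W_0$ as in Section 5.1. A component of a compact metric space has a basis of open and closed neighbourhoods. So we can cover $B_\beta$ by finitely many *pairwise disjoint* open subsets of $M$, each contained in one of these neighbourhoods. Let $O$ be their union. Any connected family of leaves contained in $O$ then lies in a single $W_0$.

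*The ordinal $\beta$ is not a limit ordinal.* Otherwise $B_\gamma\subset O$ for some $\gamma<\beta$, by compactness. Apply Proposition 5.2(i), taking for $\Omega=\mathcal A$ any connected component of $\mathcal B_\gamma$. By (3.1), this component is compact. This contradicts the minimality of $\beta$.

*The ordinal $\beta$ is not a successor.* Suppose that $\beta=\gamma+1$, and let $\mathcal A$ be a non-compact connected component of $\mathcal B_\gamma$. Leaves of $\mathcal A$ whose counts tend to infinity accumulate only on $B_\beta$. By (3.1), there is a compact set $K\subset\mathcal A$ outside which all leaves lie in $O$.

Since $\mathcal A$ is connected, locally connected and locally compact, some component $\Omega$ of $\mathcal A\setminus K$ is not relatively compact. Its boundary lies in $K$, its leaves lie in a single $W_0$, and their counts are unbounded. This contradicts Proposition 5.2(ii).

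*Conclusion.* Thus $\beta=0$ and $B\subset O$. Suppose that the counts are unbounded on $\mathcal U$. Stable leaves whose counts tend to infinity accumulate only on $B$. So all leaves of $\mathcal U$ outside a compact set lie in $O$, and these leaves are elliptic by Section 5.1. Hence $g=1$. Every stable leaf is finitely covered by a leaf without holonomy, so all leaves of $\mathcal U$ are elliptic. The preceding argument now applies with $\mathcal A=\mathcal U$, and gives a contradiction.

The counts are therefore bounded on the dense set $U$. If $B$ contained a point $x$, Lemma 3.2(c) would place stable points on $P_x\subset B$. So $B$ is empty. ∎

*Proof of Corollary A.1.* All holonomy groups are finite, so the leaf space is compact and Hausdorff. By Reeb's theorem it is locally the quotient of a transverse section by a finite group of biholomorphisms. The projection from $M$ is holomorphic in these charts. ∎

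## 6 A transversely holomorphic example: proof of Theorem B

Let the Heisenberg group $H=\mathbb C\times\mathbb R$ act on $\mathbb C^2\subset\mathbb P^2$ by
$$(b,c)\cdot(w,u)=\bigl(w+b,\ u+2i\bar b\,w+i|b|^2+c\bigr).$$
It acts simply transitively on each level set of $\rho=|w|^2-\operatorname{Im}u$. The subgroup $\Gamma=\mathbb Z[i]\times\mathbb Z$ is a cocompact lattice.

The quotient $\Gamma\backslash\mathbb C^2$ is a $\mathbb C^*$-bundle over $\mathbb C/\mathbb Z[i]$, with fibre coordinate $e^{2\pi iu}$. Let $Y$ be the total space of the associated line bundle. Its zero section lies at $\rho=-\infty$, and the sets $\{\rho\le r\}\subset Y$ are compact.

Let $\mathbb D$ be the unit disc. In homogeneous coordinates $[w:u:z]$, with $\mathbb C^2=\{z=1\}$, define the $H$-equivariant map
$$\delta\colon H\times\mathbb D\to\mathbb P^2,\qquad \delta(b,c,t)=(b,c)\cdot[1:0:t]=\bigl[1+bt:\ 2i\bar b+(i|b|^2+c)t:\ t\bigr].$$
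For $t\ne0$ we have $\rho\circ\delta=|t|^{-2}$. Hence $(\delta,t/|t|)$ is an equivariant diffeomorphism from $H\times(\mathbb D\setminus\{0\})$ onto $\{\rho>1\}\times S^1$. Along $t=0$, the differential of $\delta$ in the variables $(b,t)$ is a real isomorphism. So $\delta$ is a submersion everywhere, and its fibres define a transversely holomorphic foliation of $(\Gamma\backslash H)\times\mathbb D$.

Glue this manifold to $Y\times S^1$ by $(\delta,t/|t|)$, and foliate $Y\times S^1$ by the circles $\{y\}\times S^1$. The two foliations and their transverse complex structures agree on the overlap. The result is a closed five-manifold, the union of the compact pieces $\{|t|\le1/2\}$ and $\{\rho\le4\}\times S^1$ along their common boundary.

The leaves off $\{t=0\}$ are circles by construction. On $\{t=0\}$ they are the orbits of the centre of $H$ in $\Gamma\backslash H$, which are also circles. The holonomy of each of the latter is generated by $[w:u:z]\mapsto[w:u+z:z]$, a germ of infinite order. These leaves are unstable, so the counts are unbounded. ∎

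In this example the group acting along the unstable leaves is a circle, whose character group has rank one. The rank count of Section 4.3 needs rank two.
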